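\documentclass[12pt]{article}
\usepackage{amsmath}
\usepackage{amssymb}
\newcommand{\lead}[1]{\medskip\noindent\underline{#1}:\ }
\newcommand{\NN}{\mathcal N}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Finite-size rounding of the droplet evaporation/condensation transition and the two peaks of the chemical potential}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The rounding of the droplet evaporation/condensation transition is derived rigorously for the Ising lattice gas in a periodic volume $L^d$, for all $d\ge2$ and all $T<T_c$. The transition extends over a number of particles of order $L^{d/(d+1)}$. In this window the chemical potential measured by Widom insertion has two peaks with logistic weights, and the canonical chemical potential follows a $\tanh$ law with explicit constants. This proves the window predicted by Binder and questioned by Biskup, Chayes and Koteck\'y.
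\end{abstract}

A finite system has no sharp phase transition, and the way in which a transition is rounded depends on the ensemble. For an Ising ferromagnet below $T_c$ in a field $H$, the answer has long been known \cite{PF,BL}. The system behaves as a mixture of two states, and the jump of the magnetization becomes a hyperbolic tangent in the variable $HL^d$. At low temperatures this is a theorem \cite{BK}.

Much less has been proved at fixed magnetization, that is, for a lattice gas with a fixed particle number $N$. A small excess of particles stays dissolved in the gas, and a droplet appears when the excess reaches the order $L^{d^2/(d+1)}$ \cite{BKa,BCK1,B,NH}. Biskup, Chayes and Koteck\'y proved this for $d=2$, with the exact threshold \cite{BCK2}, and derived the Gibbs--Thomson formula in the same regime \cite{BCK3}. Binder \cite{B} argued phenomenologically that the chemical potential, measured from coexistence, drops at the transition by the factor $(d-1)/(d+1)$, and that the drop is rounded over a density interval of order $L^{-d^2/(d+1)}$. A related two-state argument describes the rounding in temperature \cite{ZJ}.

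The Comment \cite{Com} doubted both the meaning of this chemical potential and the derivation of the window, the latter because of lower order corrections. In his Reply \cite{Rep}, Binder pointed to simulations of a Lennard-Jones fluid in which the chemical potential, sampled by Widom's method \cite{W}, has a distribution with two peaks (see also \cite{MVMB}). The difficulty behind the objection is real. The rigorous estimates of \cite{BCK2} give free energies up to a diverging error, whereas the rounding takes place where two free energies differ by an amount of order $k_BT$.

Here we determine the rounding and prove the two-peak law for the lattice gas, in every dimension $d\ge2$ and at every subcritical temperature. We never compute the two free energies precisely. We show instead that the insertion observable controls how each of them changes when one particle is added.

Consider occupation numbers $\eta_x=(1+\sigma_x)/2$ on the torus $(\mathbb Z/L\mathbb Z)^d$, of volume $V=L^d$. Let $P$ be the zero-field Ising measure, with weight $\exp(\beta\sum_{\langle xy\rangle}\sigma_x\sigma_y)$ and $\beta>\beta_c$. Put
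\[
\NN=\sum_x\eta_x,\qquad Z_N=P(\NN=N),\qquad P_N=P(\,\cdot\mid\NN=N),
\]
with expectations $E$ and $E_N$. If $k_x$ is the number of occupied neighbors of $x$, the weight for inserting a particle at $x$ is $a_x=(1-\eta_x)e^{4\beta(k_x-d)}$. Define
\[
W=\frac1{\NN+1}\sum_xa_x,\qquad \hat\mu=-\ln W,\qquad \mu_N=\ln\frac{Z_N}{Z_{N+1}} .
\]
Thus $\hat\mu$ is the chemical potential measured in one configuration, and $\mu_N$ is the free energy cost of one more particle. Both are in units of $k_BT$ and relative to coexistence. Let $\eta^x$ be $\eta$ with a particle added at $x$. Every configuration of $N+1$ particles arises in $N+1$ ways as some $\eta^x$, so for any function $f$,
\begin{equation}\label{widom}
Z_{N+1}E_{N+1}[f]=\frac{Z_N}{N+1}\,E_N\Big[\sum_xa_x(\eta)f(\eta^x)\Big].
\end{equation}
The case $f=1$ is Widom's formula $e^{-\mu_N}=E_N[W]$.

Let $m$ be the spontaneous magnetization and $\rho=(1-m)/2$ the density of the gas. Write $\langle\cdot\rangle$ for the infinite-volume gas (minus) phase, and put $\chi=\sum_x\langle\eta_0;\eta_x\rangle$. With $\gamma=(d-1)/d$, let $wn^\gamma$ be the surface free energy, in units of $k_BT$, of a Wulff droplet holding $n$ excess particles; see (\ref{wulff}) below. The scales are
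\[
\ell=L^{d/(d+1)},\qquad v=\ell^d=V/\ell,\qquad s=\ell^{d-1}=v^2/V,
\]
and the scaled excess is $z_N=(N-\rho V)/v$. Finally put
\[
b_*=\Big(\frac{2\chi w}{d}\Big)^{d/(d+1)},\qquad z_*=\frac{d+1}{2}\,b_*,\qquad u_\pm=\frac{(d\pm1)b_*}{2\chi}.
\]
These are the droplet mass, the threshold and the two chemical potentials found in \cite{BCK1,B}. Let $u_0=(u_++u_-)/2$, let $A_-$ be the event $\ell\hat\mu<u_0$, and let $A_+$ be its complement. Set $q_N=P_N(A_-)$. Unless stated otherwise, limits refer to $L\to\infty$.

\lead{Theorem 1}{\it Let $d\ge2$ and $\beta>\beta_c$. There are integers $N_L$ with $z_{N_L}\to z_*$ such that the following holds for every sequence $N=N(L)$ with $z_N\to z_*$. Put
\[
t=\frac{b_*}{\chi}\,\frac{N-N_L}{\ell}.
\]
(a) For each $\delta>0$ there is $c>0$ such that $P_N(|\ell\hat\mu-u_\pm|>\delta\mid A_\pm)\le e^{-cs}$ for large $L$. The weights of the two peaks satisfy
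\begin{equation}\label{odds}
\ln\frac{q_N}{1-q_N}=(1+o(1))\,t+o(1).
\end{equation}
(b) The canonical chemical potential and its slope satisfy
\begin{align}
\ell\mu_N&=\frac{b_*}{2\chi}\Big(d-\tanh\frac t2\Big)+o(1),\label{tanh}\\
\ell^2(\mu_{N+1}-\mu_N)&=-\Big(\frac{b_*}{2\chi}\Big)^2\frac1{\cosh^2(t/2)}+o(1).\label{sech}
\end{align}
(c) Let $\mathcal D$ be the maximum of $v^{-1}\sum_{x\in Q}(\eta_x-\rho)$ over cubes $Q$ of radius $\ell$. Under $P_N(\cdot\mid A_+)$, $\mathcal D\to0$ in probability. Under $P_N(\cdot\mid A_-)$, $\mathcal D$ exceeds a positive constant with probability tending to one.}

\medskip
In particular, for fixed $t$ the law of $\ell\hat\mu$ converges to
\[
\frac{1}{1+e^{t}}\,\delta_{u_+}+\frac{1}{1+e^{-t}}\,\delta_{u_-},
\]
and by (c) the lower peak consists of the configurations in which particles have condensed. The width of the window in density is of order $\ell/V=L^{-d^2/(d+1)}$.

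We also obtain the whole histogram on a logarithmic scale. Put $g_x=a_x-\eta_x$ and $\kappa=\rho^{-2}\sum_x\langle g_0g_x\rangle-1/\chi$; we shall see that $\kappa>0$. Define
\begin{gather*}
I_0(n,u)=\frac{n^2}{2\chi}+\frac{(u-n/\chi)^2}{2\kappa},\qquad \Phi(b,n,u)=wb^\gamma+I_0(n,u),\\
F_z(u)=\min_{b\ge0}\Phi(b,z-b,u).
\end{gather*}

\lead{Theorem 2}{\it If $z_N\to z\in\mathbb R$, then under $P_N$ the variable $\ell\hat\mu$ obeys a large deviation principle with speed $s$ and rate function $F_z(u)-\min F_z$.}

\medskip
We first prove Theorem 2 and then deduce Theorem 1 from it and (\ref{widom}). The required estimates concern the droplet mass and the insertion weights jointly, and are derived below for all $d\ge2$. The competition between a droplet and a Gaussian background is the mechanism of \cite{BCK1,BCK2}. Our background configuration is a cluster version of the phase of small contours used in \cite{IS,BCK2}.

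We use the Fortuin--Kasteleyn representation with $p=1-e^{-2\beta}$, in which the clusters of open edges receive independent fair signs \cite{G}. The joint law on the torus is again called $P$. The edge measure in a cube $Q$ with boundary condition $\xi$ is $\phi_Q^\xi$, where $\xi=0$ is free and $\xi=1$ is wired. These measures have the domain Markov property and are monotone in $\xi$. Given all other edges, an edge is open with probability between $p/2$ and $p$. The infinite-volume measure is unique \cite{Bo2}, and its infinite cluster has density $m$.

Distances are in the maximum norm, and radii are rounded to integers. The cube of radius $r$ about $x$ is $B_r(x)$. The inner boundary of $Q$ is $\partial Q$, and $2Q$ is the concentric cube of twice the radius. A $Q$-cluster is a component of the open edges inside $Q$; it is crossing if it meets all faces. The letters $c,C$ denote positive constants. We take three results from the literature.

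\lead{(A) Coarse graining}Put $\alpha=m/4$. For a constant $l$, call $Q$ \emph{regular} if it has a crossing $Q$-cluster, its \emph{giant}, with at least $3\alpha|Q|$ sites, and at most $\alpha|Q|$ other sites lie in $Q$-clusters which have diameter at least $l$ or meet $\partial Q$. Call a cube of radius $r$ \emph{good} if it has a crossing $Q$-cluster that contains every open path in $Q$ of diameter at least $r$. For a suitable $l$, all large $r$ and all $\xi$,
\[
\phi^\xi_{2Q}(Q\text{ not regular})\le e^{-cr^{d-1}},\qquad \phi^\xi_{2Q}(Q\text{ not good})\le e^{-cr}.
\]
For $d\ge3$ this is \cite[Theorems 1.2 and 3.1]{P} together with \cite{Bo1}; for $d=2$ see \cite{CM}. (The $Q$-clusters of diameter less than $l$ that meet $\partial Q$ hold only $O(r^{d-1})$ sites.) By the second bound, the probability that the cluster of the origin in $\mathbb Z^d$ is finite with diameter at least $r$ is at most $Ce^{-cr}$.

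\lead{(B) Ratio mixing}For every event $A$ determined by the edges of a cube $Q$ of large radius $r$,
\[
|\phi^0_{2Q}(A)-\phi^1_{2Q}(A)|\le e^{-cr}\phi^1_{2Q}(A).
\]
This is ratio weak mixing, with the conditioning event that a layer of edges around $2Q$ is closed or open. It is proved in \cite{DGR} for $d\ge3$ and follows from \cite{A} and duality for $d=2$.

\lead{(C) Wulff's theorem}Let $P^-_Q$ be the Ising measure in $Q$ with minus boundary condition. There are $w>0$ and $\nu_0>0$ such that for $0<\nu\le\nu_0$, as $|Q|\to\infty$,
\begin{equation}\label{wulff}
\ln P^-_Q\Big(\sum_{x\in Q}(\eta_x-\rho)\ge\nu|Q|\Big)=-w\,(\nu|Q|)^\gamma+o(|Q|^\gamma).
\end{equation}
See \cite{I} for $d=2$, and \cite{CP} together with \cite{Bo1,Bo2} for $d\ge3$. By monotonicity and continuity, the error is uniform in $\nu\in[0,\nu_0]$.

\medskip
To separate the gas from the droplet, put $R=(\ln L)^2$. Call a cluster, and each of its sites, \emph{large} if its diameter is at least $2R$, and \emph{small} otherwise. Attach an independent fair sign to each site, and give each small cluster the sign of its lexicographically first site. Large clusters receive fresh independent signs. Let $U$ be the union of the large plus clusters, and let $\eta^\circ$ be $\eta$ with $U$ emptied. Define
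\[
Y=\frac1v\sum_x\Big(\eta_x^\circ-\rho,\ -\frac{g_x(\eta^\circ)}{\rho}\Big),\qquad
\hat u=-\frac1{\rho v}\sum_xg_x(\eta).
\]
Then, exactly,
\begin{equation}\label{exact}
\NN=\rho V+|U|+vY_1,\qquad W=1-\frac{\rho v\hat u+1}{\NN+1}.
\end{equation}

The three variables $\eta^\circ_x-\rho$, $g_x(\eta^\circ)$ and $\mathbf 1\{x\text{ large}\}-m$ are bounded. They depend only on the edges and site signs within distance $3R$ of $x$. We shall use the following mixing property.

\smallskip
(M) Let $\Gamma$ be a site or a cube of side at most $R^{d+2}$. Condition on any edges and site signs at distance more than $7R$ from $\Gamma$. Then the joint law of these variables in $\Gamma$ is within $e^{-cR}$, in total variation, of their law in the gas phase, where $\eta^\circ$ is read as $\eta$ and ``large'' as ``in the infinite cluster''.

\smallskip\noindent
Indeed, by (B), a boundary condition at distance $2R$ changes the probability that an edge is open by at most $e^{-cR}$. A monotone coupling and a union bound over edges then compare the conditional law with the infinite-volume one. By (A), finite large clusters meet the neighborhood of $\Gamma$ with probability at most $e^{-cR}$. The same argument, with $R$ a small multiple of $|x|$, shows that covariances of local functions at separation $x$ decay exponentially in the gas phase.

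The definition of $a_x$ gives
\begin{equation}\label{mart}
E[g_x\mid\eta_y,\ y\ne x]=0,
\end{equation}
and the same holds in the gas phase. All three variables above are therefore centered in that phase.

Call an event \emph{negligible} if, for every $K$, its probability is at most $e^{-Ks}$ for large $L$. All such estimates below are uniform in the cubes involved, so they survive unions over polynomially many choices of cubes.

\lead{Lemma 1}{\it Let $f_x$ be one of the three variables above. For every set $\Gamma$ of sites and all $y\ge2$,
\begin{gather*}
P\Big(\Big|\sum_{x\in\Gamma}f_x\Big|\ge y\Big)\le2e^{-cy^2/(R^d|\Gamma|)},\\
P\Big(\Big|\sum_{x\in\Gamma}g_x(\eta)\Big|\ge y\Big)\le Ce^{-cy^2/|\Gamma|}.
\end{gather*}}

\lead{Proof}Split $\Gamma$ into $k\le CR^d$ classes, each with mutual distances above $20R$. By (M), each term has conditional mean $O(e^{-cR})$ given the others in its class. Apply Hoeffding's lemma successively within each class, and H\"older's inequality across the classes. This gives
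\[
E\exp\Big(\theta\sum_\Gamma f_x\Big)\le\exp(Ck\theta^2|\Gamma|+|\theta|),
\]
and the first bound follows. For the second, split $\Gamma$ into $2d+1$ sets without adjacent sites. Given the spins outside one such set, its terms are independent and bounded, and are centered by (\ref{mart}). Hoeffding's inequality applies. $\square$

\medskip
Since $v/R^d\gg s$, the following holds for any fixed $\eps,J,\lambda_1$, outside a negligible event.

\smallskip
(S) On every union of at most $J$ cubes of radius at most $\lambda_1\ell$, each of the four sums in Lemma 1 is at most $\eps v$ in absolute value.

\lead{Lemma 2}{\it We have $\kappa>0$. Fix $J$ and $\lambda_1$, and let $D$ be a union of at most $J$ cubes of radius at most $\lambda_1\ell$, possibly empty. There is a variable $Y^D$, a function of the edges and site signs, such that $|Y-Y^D|>\eps$ is negligible for each $\eps>0$. Given the edges in $D$, it obeys a large deviation principle with speed $s$ and rate $I_0$, uniformly in $D$ and in the state of those edges.}

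\lead{Proof}Let $\Sigma$ be the covariance matrix per site of $(\eta_x-\rho,-g_x/\rho)$ in the gas phase. By (\ref{mart}), $\langle g_0\eta_x\rangle=0$ for $x\ne0$, while $g_0\eta_0=-\eta_0$. Hence
\[
\Sigma=\begin{pmatrix}\chi&1\\1&\chi^{-1}+\kappa\end{pmatrix}.
\]

To see that $\Sigma$ is positive definite, put into an empty region either nothing, one particle, or an adjacent pair. With $j=e^{4\beta}$, the changes of $(\NN,j^d\sum a_x)$ are
\[
(0,0),\qquad(1,\,2d(j-1)-1),\qquad(2,\,(4d-2)(j-1)-2).
\]
These points are not collinear. Now take a periodic array of disjoint cubes of radius $10$, and condition on the spins outside their central cubes of radius $5$. The central cubes are then independent, and the sums split into their separate contributions. On average a positive fraction of them have empty surroundings. Each of these contributes a variance bounded below to any fixed nontrivial combination of the two sums. Thus $\Sigma>0$, which gives $\kappa>0$, and $I_0(y)=\frac12y\cdot\Sigma^{-1}y$.

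Place blocks of side $h=R^{d+2}$ in the torus, separated by corridors of width $20R$, and discard those within $20R$ of $D$. Let $Y^D$ be the part of the sum $Y$ coming from the remaining blocks. Only $O(VR^{-d-1})$ sites are omitted, so Lemma 1 gives $P(|Y-Y^D|>\eps)\le Ce^{-c\eps^2Rs}$.

Let $H$ be the sum over one block, without the factor $1/v$. Since $h^d/\ell\to0$, Taylor's formula and (M) give, for fixed $\theta\in\mathbb R^2$,
\[
E\big[e^{\theta\cdot H/\ell}\mid\text{other blocks, edges in }D\big]
=1+\frac{h^d}{2\ell^2}\big(\theta\cdot\Sigma\theta+o(1)\big),
\]
uniformly in the conditioning. There are $(1+o(1))V/h^d$ blocks, and $s/v=1/\ell$, $V/\ell^2=s$. Therefore
\[
s^{-1}\ln E\big[e^{s\theta\cdot Y^D}\mid\text{edges in }D\big]\to\tfrac12\theta\cdot\Sigma\theta
\]
uniformly. The G\"artner--Ellis theorem \cite{DZ}, applied along an arbitrary sequence of conditionings, completes the proof. $\square$

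\medskip
Next we show that the large clusters, apart from the main one, occupy a bounded number of regions of size $\ell$. The proof uses the classical stopping argument of Calder\'on and Zygmund.

\lead{Lemma 3}{\it For each $K$ there are a constant $M\ge1$ and an edge event $\Omega_K$, with $P(\Omega_K^c)\le e^{-Ks}$ for large $L$, on which the following holds. There is a cluster $\mathcal C_0$ with at least $3\alpha V$ sites, and the set $X$ of large sites outside $\mathcal C_0$ has $|X|\le Mv$. For each $\eps>0$ there is $J=J(K,\eps)$ such that, for large $L$, all but $\eps v$ sites of $X$ lie in $J$ cubes of radius $\ell$, and all but $\eps v$ sites of $X$ lie in $J$ clusters.}

\lead{Proof}Call a cube of radius $r\in[R,L/10]$ \emph{defective} if it is not regular, or if $r=R$ and it is not good. Give it the cost $\psi(r)=r^{d-1}$ for $r>R$, and $\psi(R)=R$. A family of cubes is \emph{separated} if their doubles are disjoint. By (A) and the Markov property, all cubes of a given separated family are defective with probability at most $\prod_i e^{-c\psi(r_i)}$.

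Let $\Omega_K$ be the event that every separated family of defective cubes has total cost at most $K's$. Then
\[
P(\Omega_K^c)\le e^{-cK's/2}\exp\Big(V\sum_{r\ge R}e^{-c\psi(r)/2}\Big)\le2e^{-cK's/2},
\]
which is at most $e^{-Ks}$ for a suitable $K'$.

On $\Omega_K$, all cubes of radius $r_1=2(K's)^{1/(d-1)}=O(\ell)$ are regular. In a regular cube $Q$, at most $\alpha|Q|$ large sites lie outside the giant. Two cubes of radius $r_1$ that differ by a unit shift therefore have intersecting giants. So all these giants belong to one cluster $\mathcal C_0$, and averaging gives $|\mathcal C_0|\ge3\alpha V$. Moreover, $X$ has density at most $\alpha$ in every cube of radius $r_1$.

Let $X'$ be a union of large clusters. Suppose that $r'\in[R,L/10]$ is such that every cube of radius $r'$ in which $X'$ has density above $\alpha$ is defective. For $x\in X'$, let $r(x)$ be the largest $r\in[R,r']$ for which $X'$ has density above $\alpha$ in $B_r(x)$. Put $r(x)=R$ if there is none. We claim that $B_{r(x)}(x)$ is defective.

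If the largest radius is $r'$, this is the hypothesis. If it exists and is smaller, the density lies in $(\alpha,2\alpha]$. In a regular cube this is impossible: the density is at least $3\alpha$ if the giant is in $X'$, and at most $\alpha$ otherwise. Finally, suppose that there is no such radius and that $B_R(x)$ is regular. Its giant is then disjoint from $X'$. But an open path from $x$ reaches distance $R$, so the cube is not good. This proves the claim.

Choose among these cubes greedily, in order of decreasing radius. We obtain a separated family $B_{r_i}(x_i)$ such that the cubes $B_{4r_i}(x_i)$ cover $X'$. Since $\sum\psi(r_i)\le K's$, for each fixed $\delta>0$ and large $L$,
\begin{equation}\label{cover}
\sum_{r_i\le\delta\ell}|B_{4r_i}|\le9^d\delta K'v,\qquad \#\{i:r_i>\delta\ell\}\le K'\delta^{1-d}.
\end{equation}

Apply this first to $X'=X$ and $r'=r_1$. Taking $\delta\ell\ge r_1$ gives $|X|\le Mv$. Taking $\delta$ small gives the covering by cubes of radius $\ell$. Then apply it to the union $X'$ of all large clusters with at most $\alpha(\delta\ell)^d$ sites, with $r'=\delta\ell$. Such clusters cannot contain the giant of a regular cube of radius $r'$, so the hypothesis holds. Hence $|X'|\le9^d\delta K'v$. The rest of $X$ consists of at most $M/(\alpha\delta^d)$ clusters. $\square$

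\medskip
One consequence will be used twice. Suppose that $\Omega_K$ and (S) hold and that $\mathcal C_0$ is minus. Then $U\subset X$. Outside the $J$ covering cubes, enlarged by one site, $g_x(\eta)$ and $g_x(\eta^\circ)$ differ at no more than $C\eps v$ sites. On the union of these cubes both sums are small by (S). Thus
\begin{equation}\label{uY}
|\hat u-Y_2|\le C\eps,
\end{equation}
with $C$ independent of $K$ and $J$.

The cost of a droplet is most conveniently expressed by a monotone edge variable. For a cube $Q$ put
\[
\Theta_Q=m|Q|-\#\{x\in Q:\ x\text{ is connected to }\partial Q\}.
\]
This is a decreasing function of the edges in $Q$. Let $X_Q$ be the set of large sites of $Q$ that are not connected to $\partial Q$. Small sites connected to $\partial Q$ lie within $2R$ of it. So if $Q$ has radius $O(\ell)$, then (S) gives
\begin{equation}\label{theta}
\big|\,|X_Q|-\Theta_Q\big|\le2\eps v.
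\end{equation}
On $\Omega_K$ we also have $X_Q\subset X$, because $\mathcal C_0$ does not fit in $Q$.

\lead{Lemma 4}{\it For each $b_0$ there is $\lambda_0$ such that, for each $\lambda_1>\lambda_0$,
\[
\phi^\xi_{2Q}(\Theta_Q\ge bv)=\exp\{-s(wb^\gamma+o(1))\},
\]
uniformly in $\xi$, in $b\in[0,b_0]$ and in cubes $Q$ with radius in $[\lambda_0\ell,\lambda_1\ell]$.}

\lead{Proof}Choose $\lambda_0$ so that $(b_0+1)v\le\nu_0|Q|$. We first treat $\phi^1_Q$. It is obtained from $P$ by conditioning all edges within $\partial Q$ to be open. This event has probability $e^{-O(s)}$, so (S) and Lemma 3, with $K$ as large as we please, remain available.

Condition further on the cluster of $\partial Q$ being minus. The spins inside then have law $P_Q^-$, and $U\cap Q\subset X_Q$. By (S),
\[
\Big|\sum_{x\in Q}(\eta_x-\rho)-|U\cap X_Q|\Big|\le\eps v.
\]
By (\ref{theta}), the excess in $Q$ is therefore at most $\Theta_Q+3\eps v$. It is at least $\Theta_Q-4\eps v$ if those of the $J$ clusters of Lemma 3 which lie in $X_Q$ are plus. Given the edges, this has probability at least $2^{-J}$. Apply (\ref{wulff}) with $K$ large, and let $\eps\to0$. We get
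\begin{equation}\label{wired}
\phi_Q^1(\Theta_Q\ge bv)=\exp\{-s(wb^\gamma+o(1))\}.
\end{equation}

For the decreasing event $A=\{\Theta_Q\ge bv\}$, monotonicity and (B) give
\[
\phi^1_Q(A)\le\phi^\xi_{2Q}(A)\le\phi^0_{2Q}(A)\le2\phi^1_{2Q}(A).
\]
Since $X_Q\subset X_{2Q}$, (\ref{theta}) shows that $\Theta_{2Q}\ge\Theta_Q-4\eps v$, outside an event that is negligible also under $\phi^1_{2Q}$. Now use (\ref{wired}) for $Q$ and for $2Q$, and let $\eps\to0$. $\square$

\medskip
We can now combine the droplet and the background. Put $\Xi=(|U|/v,\,Y_1,\,\hat u)$.

\lead{Lemma 5}{\it For $b\ge0$ and $n,u\in\mathbb R$, both the upper and the lower limit of
\[
s^{-1}\ln P(|\Xi-(b,n,u)|<\delta)
\]
as $L\to\infty$ tend to $-\Phi(b,n,u)$ as $\delta\to0$.}

\lead{Proof}Fix $K>\Phi(b,n,u)+1$. Then fix a small $\eps$, and take $M$ and $J$ from Lemma 3.

For the upper bound we may assume $\Omega_K$, and (S) with tolerance $\eps/J$. Since $|U|=O(v)$, the cluster $\mathcal C_0$ is minus. Hence $|X|\ge(b-\delta)v$, and $Y$ is within $\delta+C\eps$ of $(n,u)$ by (\ref{uY}).

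Enlarge the $J$ covering cubes to radius $\lambda\ell$, with $\lambda$ initially a large constant $\lambda'\ge\lambda_0(M)$. As long as two centers are within $10\lambda\ell$ of each other, delete one of them and multiply $\lambda$ by $11$. This preserves the covering and ends with $\lambda\in[\lambda',11^J\lambda']$. About each remaining center choose a cube $Q_i$, with radius in $[\lambda\ell,2\lambda\ell]$, such that $S_i=X\cap\partial Q_i$ satisfies
\[
|S_i|\le\frac{Mv}{\lambda\ell}=\frac{Ms}{\lambda}.
\]
This is possible because the boundaries of concentric cubes are disjoint. The cubes $2Q_i$ are disjoint. Put $b_i=(|X\cap Q_i|/v-2\eps/J)_+$, so that $\sum b_i\ge b-\delta-3\eps$. Discard the indices with $b_i=0$.

As in the usual proofs of Wulff's theorem \cite{CP}, we cut the thin connections leaving the cubes. Let $\mathcal E_i$ be the event that $\Theta_{Q_i}\ge b_iv$ after all edges of $Q_i$ incident to $S_i$ have been closed. This event occurs. Indeed, $X$ is a union of clusters, so after the closing no site of $X\setminus S_i$ is connected to $\partial Q_i$. By (S), the number of sites that are so connected is at most
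\[
m|Q_i|+\eps v/J-|X\cap Q_i|+O(Rs).
\]

Now regard $\lambda$ and the data $(Q_i,S_i,b_i)$ as fixed. The event $\mathcal E_i$ does not depend on the edges at $S_i$. Given all other edges, these are all closed with probability at least $(1-p)^{2d|S_i|}$. Hence Lemma 4 gives, for any $\xi$,
\[
\phi^\xi_{2Q_i}(\mathcal E_i)\le(1-p)^{-2d|S_i|}\exp\{-s(wb_i^\gamma-o(1))\}.
\]
These bounds multiply by the Markov property, and $\sum b_i^\gamma\ge(\sum b_i)^\gamma$. The events $\mathcal E_i$ depend only on the edges in $D=\bigcup Q_i$. Outside a negligible event, $Y^D$ is within $\delta+C\eps$ of $(n,u)$, and Lemma 2 bounds the conditional probability of this.

It remains to sum over the data. There are polynomially many choices of cubes and of numbers $b_i$. Since $|\partial Q_i|\le C\lambda^{d-1}s$, there are at most $\exp(CMs\lambda^{-1}\ln\lambda)$ choices of each $S_i$. Choose $\lambda'$ so large, depending on $J$, $M$ and $\eps$, that the choices of the sets $S_i$ and the factors $(1-p)^{-2d|S_i|}$ together contribute at most $e^{\eps s}$. The probability in the lemma is then at most
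\[
2e^{-Ks}+\exp\Big\{-s\Big(w(b-\delta-3\eps)_+^\gamma+\inf_{|y-(n,u)|\le\delta+C\eps}I_0(y)-\eps-o(1)\Big)\Big\}.
\]
Letting $\eps,\delta\to0$ proves the upper bound.

For the lower bound take one cube $Q$ of radius $\lambda_0(b+1)\ell$. By Lemma 4, applied at $b$ and at $b+\eps$,
\[
P\big(bv\le\Theta_Q<(b+\eps)v\big)\ge e^{-s(wb^\gamma+o(1))}.
\]
Given the edges in $Q$, the event $|Y^Q-(n,u)|<\eps$ has probability at least $e^{-s(I_0(n,u)+o(1))}$. Intersect these two events with $\Omega_K$, which costs nothing by the choice of $K$. None of the three events involves the signs of the large clusters.

Now make $\mathcal C_0$ minus. Make each of the $J$ clusters of Lemma 3 plus if it lies in $X_Q$, and minus otherwise. This has conditional probability at least $2^{-J-1}$, and it gives $\big||U|-|X_Q|\big|\le\eps v$. After negligible events are removed, (\ref{uY}) and (\ref{theta}) place $\Xi$ within $C\eps$ of $(b,n,u)$. Taking $C\eps<\delta$ completes the proof. $\square$

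\lead{Proof of Theorem 2}By Lemmas 1 and 2, $\hat u$ and $Y_1$ are exponentially tight at speed $s$. On $\{\NN=N\}$ we have $|U|/v+Y_1=z_N$. A finite covering and Lemma 5 therefore give, for every closed set $\mathcal F\subset[0,\infty)\times\mathbb R^2$,
\begin{multline}\label{upper}
\limsup s^{-1}\ln P(\NN=N,\ \Xi\in\mathcal F)\\
\le-\inf\{\Phi(b,n,u):(b,n,u)\in\mathcal F,\ b+n=z\}.
\end{multline}

For the lower bound we must reach the exact value $N$. Fix $u$ and a small $\eps>0$. Apply Lemma 5 at a point realizing $F_{z-2\eps}(u)$. Since $\NN$ takes only $V+1$ values, there is $N'\in[N-4\eps v,N]$ with
\[
P(\NN=N',\ |\hat u-u|<\eps)\ge\exp\{-s(F_{z-2\eps}(u)+o(1))\}.
\]
Adding a particle changes $\hat u$ by at most $C_1/v$. For $0\le j\le N-N'$ let
\[
\mathcal T_j=\{\NN=N'+j,\ |\hat u-u|<\eps+C_1j/v\}.
\]
By (\ref{exact}), $W\ge1-C/\ell$ on $\mathcal T_j$, where $C$ depends on $u$. Then (\ref{widom}) gives
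\[
P(\mathcal T_{j+1})\ge E[W;\mathcal T_j]\ge(1-C/\ell)P(\mathcal T_j).
\]
The at most $4\eps v$ steps thus cost a factor no smaller than $e^{-C\eps s}$. Since $F_z(u)$ is continuous in $z$, letting $\eps\to0$ gives, for every $\delta>0$,
\begin{equation}\label{lower}
\liminf s^{-1}\ln P(\NN=N,\ |\hat u-u|<\delta)\ge-F_z(u).
\end{equation}

Equations (\ref{upper}) and (\ref{lower}) imply $s^{-1}\ln Z_N\to-\min F_z$, and hence the large deviation principle for $\hat u$ under $P_N$. By (\ref{exact}), $\ell\hat\mu=\hat u+o(1)$ uniformly for bounded $\hat u$. Exponential tightness transfers the principle to $\ell\hat\mu$. $\square$

\lead{Proof of Theorem 1}The minima of $F_z$ are the points $u=(z-b)/\chi$, where $b$ minimizes $\Psi_z(b)=wb^\gamma+(z-b)^2/(2\chi)$. For $b>0$,
\[
\Psi_z(b)-\Psi_z(0)=\frac b\chi\big(\zeta(b)-z\big),\qquad \zeta(b)=\chi wb^{-1/d}+\frac b2 .
\]
The function $\zeta$ has its unique minimum at $b_*$, with $\zeta(b_*)=z_*$. For $z<z_*$ the only minimizer of $\Psi_z$ is therefore $0$. For $z=z_*$ the minimizers are $0$ and $b_*$, which correspond to $u_+$ and $u_-$. For $z>z_*$ all minimizers lie in $\{\zeta<z\}$, and this set shrinks to $b_*$ as $z\downarrow z_*$.

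Let $z_N\to z_*$. By Theorem 2, $P_N(A_\pm)=e^{-o(s)}$, while $\ell\hat\mu$ lies outside the $\delta$-neighborhood of $\{u_+,u_-\}$ with probability at most $e^{-cs}$. This proves the first statement of (a). Since $W$ is bounded by a constant, it also gives
\begin{equation}\label{moments}
E_N\big[(\ell(1-W))^k\mid A_\pm\big]\to u_\pm^k,\qquad k=1,2.
\end{equation}

Adding a particle changes $W$ by $O(1/V)$. It can move a configuration between $A_+$ and $A_-$ only if $\ell\hat\mu=u_0+o(1)$, and this has probability at most $e^{-cs}$. So (\ref{widom}), with $f$ the indicator of $A_\pm$, yields
\begin{align*}
Z_{N+1}P_{N+1}(A_\pm)&=Z_N\big(E_N[W;A_\pm]+O(e^{-cs})\big)\\
&=Z_NP_N(A_\pm)\Big(1-\frac{u_\pm+o(1)}{\ell}\Big).
\end{align*}
For the odds $\mathcal O_N=q_N/(1-q_N)$ this means
\begin{equation}\label{step}
\ln\mathcal O_{N+1}-\ln\mathcal O_N=\frac{u_+-u_-+o(1)}\ell=\frac{b_*/\chi+o(1)}{\ell}.
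\end{equation}
This holds along every sequence with $z_N\to z_*$. It is therefore uniform on any interval $|z_N-z_*|\le\delta_L$ with $\delta_L\to0$.

For small fixed $\delta>0$, Theorem 2 and the description of the minima give $q_N\to0$ if $z_N\to z_*-\delta$, and $q_N\to1$ if $z_N\to z_*+\delta$. Letting $\delta\to0$ slowly, we find $N_L$ with $z_{N_L}\to z_*$ and $q_{N_L}\le\frac12<q_{N_L+1}$. By (\ref{step}), $\ln\mathcal O_{N_L}=O(1/\ell)$. Summing (\ref{step}) between $N_L$ and $N$ proves (\ref{odds}). In particular $q_N=(1+e^{-t})^{-1}+o(1)$.

Widom's formula and (\ref{moments}) now give $\ell\mu_N=(1-q_N)u_++q_Nu_-+o(1)$, which is (\ref{tanh}). Next take $f=W$ in (\ref{widom}). This gives
\[
E_{N+1}[W]\,E_N[W]=E_N[W^2]+O(1/V),
\]
the identity behind Ginibre's compressibility bound \cite{Gi}. Hence
\[
\mu_{N+1}-\mu_N=-\ln\Big(1+\frac{\mathrm{Var}_N(W)}{E_N[W]^2}+O(1/V)\Big).
\]
By (\ref{moments}), $\ell^2\,\mathrm{Var}_N(W)=q_N(1-q_N)(b_*/\chi)^2+o(1)$. Since $\ell^2/V\to0$, (\ref{sech}) follows.

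For (c), recall that $P_N(A_\pm)=e^{-o(s)}$. By (\ref{upper}), $|U|/v$ then tends in probability to $0$ given $A_+$, and to $b_*$ given $A_-$. Property (S), and $\Omega_K$ with $K>\min F_{z_*}$, hold with probability tending to one under both conditional laws. By (S), the excess in each cube $Q$ of radius $\ell$ is within $\eps v$ of $|U\cap Q|$. This proves the statement for $A_+$. Given $A_-$, we have $U\subset X$. Lemma 3, with $J=J(K,b_*/4)$, then gives a cube with $|U\cap Q|\ge b_*v/(2J)$. $\square$

\medskip
In conclusion, the chemical potential of the finite canonical lattice gas is an observable that distinguishes the two competing states, and the distance between its peaks sets the width of the transition. The lower order corrections mentioned in \cite{Com} may move the center $N_L$, which we locate only up to $o(v)$. They do not affect the width or the shape of the crossover. By (\ref{sech}), the negative slope of the isotherm at the center, taken with respect to the density, grows like $L^{d(d-1)/(d+1)}$. At the same point
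\[
\frac{\mu_N-\mu_{N+1}}{\mu_N^2}\to\frac1{d^2},
\]
a relation that contains no material constant and can be tested in simulations. The proof is for the lattice gas; the corresponding statement for the Lennard-Jones fluid of \cite{Rep} is not established here.

\begin{thebibliography}{99}

\bibitem{PF} V. Privman and M. E. Fisher, J. Stat. Phys. \underline{33}, 385 (1983)

\bibitem{BL} K. Binder and D. P. Landau, Phys. Rev. B\underline{30}, 1477 (1984)

\bibitem{BK} C. Borgs and R. Koteck\'y, J. Stat. Phys. \underline{61}, 79 (1990)

\bibitem{BKa} K. Binder and M. H. Kalos, J. Stat. Phys. \underline{22}, 363 (1980)

\bibitem{BCK1} M. Biskup, L. Chayes and R. Koteck\'y, Europhys. Lett. \underline{60}, 21 (2002)

\bibitem{B} K. Binder, Physica A\underline{319}, 99 (2003)

\bibitem{NH} T. Neuhaus and J. S. Hager, J. Stat. Phys. \underline{113}, 47 (2003)

\bibitem{BCK2} M. Biskup, L. Chayes and R. Koteck\'y, Commun. Math. Phys. \underline{242}, 137 (2003)

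\bibitem{BCK3} M. Biskup, L. Chayes and R. Koteck\'y, J. Stat. Phys. \underline{116}, 175 (2004)

\bibitem{ZJ} J. Zierenberg and W. Janke, Phys. Rev. E\underline{92}, 012134 (2015)

\bibitem{Com} M. Biskup, L. Chayes and R. Koteck\'y, Comment on \cite{B}, arXiv:cond-mat/0302373 (2003)

\bibitem{Rep} K. Binder, {\it Reply to the Comment by M. Biskup, L. Chayes and R. Kotecky}, arXiv preprint (March 2003)

\bibitem{W} B. Widom, J. Chem. Phys. \underline{39}, 2808 (1963)

\bibitem{MVMB} P. Virnau, L. G. MacDowell, M. M\"uller and K. Binder, arXiv:cond-mat/0303642 (2003); L. G. MacDowell, P. Virnau, M. M\"uller and K. Binder, J. Chem. Phys. \underline{120}, 5293 (2004)

\bibitem{IS} D. Ioffe and R. H. Schonmann, Commun. Math. Phys. \underline{199}, 117 (1998)

\bibitem{G} G. Grimmett, {\it The Random-Cluster Model}, Springer, Berlin (2006)

\bibitem{Bo2} T. Bodineau, Probab. Theory Relat. Fields \underline{135}, 153 (2006)

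\bibitem{P} A. Pisztora, Probab. Theory Relat. Fields \underline{104}, 427 (1996)

\bibitem{Bo1} T. Bodineau, Probab. Theory Relat. Fields \underline{132}, 83 (2005)

\bibitem{CM} O. Couronn\'e and R. J. Messikh, Stoch. Process. Appl. \underline{113}, 81 (2004)

\bibitem{DGR} H. Duminil-Copin, S. Goswami and A. Raoufi, Commun. Math. Phys. \underline{374}, 891 (2020), Corollary 1.4

\bibitem{A} K. S. Alexander, Probab. Theory Relat. Fields \underline{110}, 441 (1998)

\bibitem{I} D. Ioffe, J. Stat. Phys. \underline{74}, 411 (1994); Probab. Theory Relat. Fields \underline{102}, 313 (1995)

\bibitem{CP} R. Cerf and A. Pisztora, Ann. Probab. \underline{28}, 947 (2000); see also T. Bodineau, Commun. Math. Phys. \underline{207}, 197 (1999)

\bibitem{DZ} A. Dembo and O. Zeitouni, {\it Large Deviations Techniques and Applications}, 2nd ed., Springer, New York (1998), Theorem 2.3.6

\bibitem{Gi} J. Ginibre, Phys. Lett. A\underline{24}, 223 (1967)

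\end{thebibliography}
\end{document}
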